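\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\KK{\mathcal{K}}
\newcommand\CS{\mathcal{S}}
\newcommand\DD{\mathcal{D}}
\newcommand\form[1]{\langle #1\rangle}
\DeclareMathOperator\supp{supp}
\DeclareMathOperator\Fix{Fix}
\DeclareMathOperator\Diff{Diff}
\DeclareMathOperator\Homeo{Homeo}
\DeclareMathOperator\Mod{Mod}
\newcommand\Dw{\Diff_+^{1+\omega}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{que}[thm]{Question}
\newtheorem*{claim}{Claim}
\numberwithin{equation}{section}

\begin{document}
\title[Free products and critical regularity]{Free products and the critical regularity of right-angled Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a compact one--manifold. Kim and Koberda proved that $(G\times\Z)*\Z$ has no faithful $C^{1+\mathrm{bv}}$ action on $M$ unless $G$ is virtually metabelian. We determine exactly the concave moduli of continuity $\omega$ for which $(F_2\times\Z)*\Z$ has a faithful $C^{1+\omega}$ action. For all other moduli, we extend the obstruction to every $G$ that is not virtually solvable. In particular, $(F_2\times\Z)*\Z$ has a faithful action that is $C^{1+\tau}$ for all $\tau<1$. By contrast, the right-angled Artin group on the path with four vertices has no faithful $C^{1+\tau}$ action for any $\tau>0$. We then compute the critical regularity of every right-angled Artin group: it is $1$, $2$ or $\infty$, according to an explicit condition on the graph. Finally, we deduce that no finite index subgroup of the mapping class group of a surface of complexity two acts faithfully on $M$ by $C^{1+\tau}$ diffeomorphisms.
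\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a compact one--manifold. This article concerns the degree of smoothness with which a free product can act on $M$. Its starting point is the theorem of Kim and Koberda~\cite{KK18} that $(G\times\Z)*\Z$ does not embed into $\Diff_+^{1+\mathrm{bv}}(M)$ when $G$ is not virtually metabelian. The basic example is $(F_2\times\Z)*\Z$, which does embed into $\Diff^1_+(M)$. We find the precise point between these two regularities at which the obstruction appears.

Together with a second obstruction, valid for every H\"older exponent, this determines the critical regularity of all right-angled Artin groups. We thereby answer Question~1.9 of~\cite{KK18} and the two questions of Kim, Koberda and Rivas in~\cite[Section 1.2]{KKR21}.

\subsection{Statement of results}

All actions preserve orientation, and each component of $M$ is a copy of $I=[0,1]$ or $S^1=\R/\Z$. The \emph{critical regularity} of a subgroup of $\Diff_+^1(M)$ is the supremum of those $r$ for which it embeds abstractly into $\Diff^r_+(M)$.

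A \emph{modulus} is an increasing concave homeomorphism $\omega$ of $[0,1]$. The group $\Dw(M)$ consists of the $C^1$ diffeomorphisms $f$ with $|f'(x)-f'(y)|=O(\omega(|x-y|))$. We put
\[L(s)=s+\log\omega(e^{-s})\qquad(s\ge0),\]
so that $\omega(x)=x\exp L(\log(1/x))$, and we write $L^n$ for the $n$--th iterate of $L$. We call $\omega$ \emph{wide} if
\[\lim_{s\to\infty}\frac{L^n(s)}{\log s}=\infty\quad\text{for every }n\ge1,\]
and \emph{narrow} otherwise. A modulus comparable near $0$ to $x\log^p(1/x)$, with $p\ge0$, is narrow. The moduli $x^\tau$ with $0<\tau<1$ are wide. So is
\[\omega_0(x)=x\exp\left(\sqrt{1+\log(1/x)}-1\right),\]
which is $O(x^\tau)$ for every $\tau<1$.

Recall that $G$ is \emph{fully residually free} if each finite subset of $G$ is mapped injectively by some homomorphism to a free group. The main result is the following.

\begin{thm}\label{t:main}
Let $\omega$ be a modulus and let $G$ be a group.
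\begin{enumerate}
\item If $\omega$ is narrow and $G$ is not virtually solvable, then $(G\times\Z)*\Z$ does not embed into $\Dw(M)$.
\item If $\omega$ is wide and $G$ is finitely generated and fully residually free, then $(G\times\Z^d)*\Z$ embeds into $\Dw(M)$ for all $d\ge0$.
\end{enumerate}
\end{thm}

\begin{cor}
The group $(F_2\times\Z)*\Z$ embeds into $\Dw(M)$ if and only if $\omega$ is wide. In particular, it embeds into $\bigcap_{\tau<1}\Diff_+^{1+\tau}(M)$, and its critical regularity is $2$ and is not attained.
\end{cor}

One further level of commutation rules out all H\"older exponents.

\begin{thm}\label{t:holder}
Suppose that a group $G$ contains elements $y_1,y_2$ with $\form{y_1,y_2}\cong F_2$, and an element $z$ of infinite order commuting with both. If neither $y_1$ nor $y_2$ has a virtually solvable centralizer in $G$, then $G*\Z$ does not embed into $\Diff_+^{1+\tau}(M)$ for any $\tau>0$.
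\end{thm}

For a finite simplicial graph $\Gamma$, the \emph{right-angled Artin group} $A(\Gamma)$ is generated by the vertices, subject to the relations that adjacent vertices commute. Let $P_k$ be the path on $k$ vertices. As in~\cite{KK18}, let $\KK_2$ be the class of disjoint unions of complete graphs, and let $\KK_3$ be the class of joins of graphs in $\KK_2$.

Call a graph \emph{basic} if it is the join of a complete graph (possibly empty) with a graph in $\KK_2$. Let $\CS$ be the class of joins of disjoint unions of basic graphs. Thus for $\Gamma\in\CS$, the group $A(\Gamma)$ is a direct product of free products of groups of the form $\Z^d\times(\Z^{n_1}*\cdots*\Z^{n_k})$.

\begin{thm}\label{t:raag}
Let $\Gamma$ be a finite simplicial graph.
\begin{enumerate}
\item \textup{(see \cite{KK18})} If $\Gamma\in\KK_3$, then $A(\Gamma)$ embeds into $\Diff^\infty_+(M)$.
\item If $\Gamma\in\CS\setminus\KK_3$, then $A(\Gamma)$ embeds into $\Dw(M)$ if and only if $\omega$ is wide.
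\item If $\Gamma\notin\CS$, then $A(\Gamma)$ does not embed into $\Diff_+^{1+\tau}(M)$ for any $\tau>0$. This is the case whenever $P_4$ is a full subgraph of $\Gamma$.
\end{enumerate}
\end{thm}

Every right-angled Artin group embeds into $\Diff^1_+(M)$, by~\cite{FF03,Jor}. So the critical regularity in the three cases is $\infty$, $2$ and $1$ respectively.

\begin{cor}\label{c:mcg}
Let $S$ be an orientable surface of genus $g$ with $n$ punctures, where $3g-3+n\ge2$. No finite index subgroup of $\Mod(S)$ embeds into $\Diff_+^{1+\tau}(M)$ for any $\tau>0$. The same holds for braid groups on at least four strands.
\end{cor}

Both obstructions rely on a statement about $C^1$ actions. We write $\supp g=M\setminus\Fix g$.

\begin{thm}\label{t:overlap}
Let $M\in\{I,S^1\}$ and suppose that $G*\Z\le\Diff^1_+(M)$. Then for every finite set $S\subseteq G\setminus\{1\}$ we have
\[\bigcap_{g\in S}\supp g\ne\varnothing.\]
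\end{thm}

For the groups in Theorem~\ref{t:raag} (3), we do not know the threshold below the H\"older scale.

\begin{que}
For which moduli $\omega$ does $A(P_4)$ embed into $\Dw(M)$?
\end{que}

\subsection{Notes and references}

The closest earlier results are those of Kim, Koberda and Rivas. They showed that $(G\times H)*\Z$ has no faithful $C^{1+\tau}$ action on $I$~\cite{KKR21} or on $S^1$~\cite{KKR24} when $G$ and $H$ are non-solvable. This settles the right-angled Artin groups that contain $(F_2\times F_2)*\Z$, and it gives Corollary~\ref{c:mcg} when $3g-3+n\ge3$. The groups $(F_2\times\Z)*\Z$ and $A(P_4)$, the group of the pentagon, and surfaces of complexity two were left open there. For these, the known obstruction was in class $C^{1+\mathrm{bv}}$~\cite{BKK19,KK18}.

Theorem~\ref{t:main} (1) does not formally contain the main theorem of~\cite{KK18}. Bounded variation is not a condition on the modulus of continuity, and that theorem also covers many solvable groups $G$.

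The case $|S|=2$ of Theorem~\ref{t:overlap} is essentially the $abt$--Lemma~\cite[Theorem 1.2]{KK18}. Our proof combines the linearization in Thurston's stability theorem~\cite{Thu} with a commutator argument of Brin and Squier~\cite{BS}, as adapted in~\cite[Lemma 3.3]{KK18}.

Controlling distortion along paths in an orbit is a method of Deroin, Kleptsyn and Navas~\cite{DKN}. The new point in Proposition~\ref{p:key} is that the path may use elements which do not commute with the diffeomorphism that is to be obstructed. Lemma~\ref{l:growth} is a form of an argument of Plante~\cite{Pla}. For H\"older moduli, Proposition~\ref{p:cent} is essentially known~\cite{Nav08,KKR21,KKR24}; we give a proof that also covers narrow moduli.

The construction in Section~\ref{s:constr} descends from those of Pixton~\cite{Pix} and Tsuboi~\cite{Tsu95}. The device of treating one word at a time on disjoint intervals appears in~\cite{FF03,BKK16}.

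\section{Background on distortion and growth}

We write $G^{(n)}$ for the derived series of $G$, and $G'=G^{(1)}$. Lebesgue measure is denoted by $|\cdot|$. The letter $C$ stands for a constant that may change from line to line. For the theorems of H\"older and Poincar\'e, see~\cite{Nav11}.

\subsection{Free products}\label{ss:free}

We use two consequences of the Kurosh Subgroup Theorem, for nontrivial groups $A$ and $B$. First, the kernel of $A*B\to A\times B$ is a nontrivial free group. Second, finitely many nontrivial normal subgroups of $A*B$ always have nontrivial intersection; see~\cite[Lemma 4.1]{KK18}.

Suppose that $G$ is infinite and that $G*\Z$ acts faithfully on $M$. A finite index subgroup $G_0\le G$ and a nontrivial subgroup of $\Z$ preserve all components of $M$. By the second fact, $G_0*\Z$ acts faithfully on one component. The hypotheses of Theorems~\ref{t:main} (1) and~\ref{t:holder} survive passage to finite index subgroups and to powers. So \emph{we assume that $M\in\{I,S^1\}$ until the end of Section~\ref{s:obs}}.

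If $g$ has a fixed point, then each component of $\supp g$ is a $g$--invariant open interval, and is determined by its left endpoint. The centralizer of $g$ permutes these intervals.

\subsection{Distortion}

Since $\omega$ is increasing and concave, both $L(s)$ and
\[\Lambda(s)=s-L(s)=-\log\omega(e^{-s})\]
are nonnegative and nondecreasing. In particular, $L$ is $1$--Lipschitz.

The \emph{distortion} of $g$ on an interval $J$ is
\[\kappa(g;J)=\sup_{x,y\in J}\log\frac{g'(x)}{g'(y)}.\]
We have $\kappa(fg;J)\le\kappa(g;J)+\kappa(f;gJ)$ and $\kappa(g^{-1};gJ)=\kappa(g;J)$. If $f$ and $g$ commute, then writing $f=g^{-1}fg$ gives
\begin{equation}\label{e:detour}
\kappa(f;J)\le\kappa(g;J)+\kappa(f;gJ)+\kappa(g;fJ).
\end{equation}

Each $f\in\Dw(M)$ satisfies $\kappa(f;J)\le C_f\,\omega(|J|)$. Let $g=a_k\cdots a_1$ be a word of length $k\le r$ in a finite set $T\subseteq\Dw(M)$. If the intervals $a_j\cdots a_1J$ with $0\le j<k$ have total length at most $m\le1$, then concavity gives
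\begin{equation}\label{e:path}
\kappa(g;J)\le C_T\,r\,\omega(m/r).
\end{equation}

The next lemma is a quantitative form of the usual proof of Kopell's Lemma.

\begin{lem}\label{l:kopell}
Let $z\in\Dw(M)$ have a fixed point, and let $J$ be a component of $\supp z$. There is a constant $C$ such that every $g\in\Diff_+^1(M)$ commuting with $z$ satisfies
\[2\kappa(g;J)\ge-\log\omega(|gJ|)-C.\]
\end{lem}
\begin{proof}
Let $E\subseteq J$ be a fundamental interval for $z$, and put $R=\lfloor1/\omega(|gJ|)\rfloor$. There is $m\in[1,R]$ with $|z^mE|\le1/R$. The derivative of $z^m$ is at most $1/(R|E|)$ at some point of $J$. It also takes the value $1$ on $J$, because $z^mJ=J$. Since $z$ preserves $gJ$ as well, \eqref{e:detour} yields
\[\log(R|E|)\le\kappa(z^m;J)\le2\kappa(g;J)+C_zR\,\omega(|gJ|)\le2\kappa(g;J)+C_z.\qedhere\]
\end{proof}

\subsection{Growth of orbits}

Given a point $x$ and a finite symmetric set $T$ of homeomorphisms, let $B_r$ be the set of images of $x$ under words of length at most $r$ in $T$. We say that $\form T$ has \emph{exponential growth at $x$} if $\liminf r^{-1}\log\#B_r>0$.

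By induction on length, we can choose for each $p\in\form Tx$ a shortest word $w_p$ with $w_px=p$, in such a way that deleting the leftmost letter of $w_p$ gives another chosen word. We refer to these as the \emph{geodesic words}.

\begin{lem}\label{l:growth}
Let $H\le\Homeo_+(M)$ and $n\ge1$, and suppose that $H^{(n)}$ does not fix $x\in M$. Then at least one of the following holds.
\begin{enumerate}[(a)]
\item A finitely generated subgroup of $H$ has exponential growth at $x$.
\item There are $t_1,\ldots,t_n\in H$ such that the points $t_1^{p_1}\cdots t_n^{p_n}x$, for $p\in\Z^n$, are pairwise distinct.
\end{enumerate}
In either case, some finite symmetric set $T\subseteq H$ satisfies $\#B_r\ge cr^n$ for some $c>0$ and all $r\ge1$.
\end{lem}
\begin{proof}
The last assertion is clear. We begin with actions on the line.

\begin{claim}
Suppose that $\form T\le\Homeo_+(\R)$ does not fix $x$ and does not have exponential growth at $x$. Then there is a nonzero homomorphism $\chi\colon\form T\to\R$ such that $gx\le hx$ implies $\chi(g)\le\chi(h)$.
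\end{claim}

Choose $t\in T$ maximizing $tx$, and put $Z=[x,tx)$. Call a set \emph{bounded} if finitely many translates of $Z$ under $\form T$ cover it. For $a\in T$, the half-open interval between $x$ and $ax$ lies in $Z$ or in $aZ$. So every interval $[gx,hx)$ is bounded.

Let $v(r)=\#(B_r\cap Z)$. As the growth is not exponential, for each $j$ there is $r_j\ge j$ with $v(r_j+j)\le(1+1/j)v(r_j-j)$. A word of length $k$ maps $B_r$ into $B_{r+k}$. Hence for each bounded set $Y$ and each $k$,
\[\#(Y\cap B_{r_j})=O(v(r_j)),\qquad \#\bigl(Y\cap(B_{r_j+k}\setminus B_{r_j-k})\bigr)=o(v(r_j)).\]
The limit $\mu(Y)$ of $\#(Y\cap B_{r_j})/v(r_j)$ along a nonprincipal ultrafilter is therefore a finitely additive invariant measure on bounded sets, with $\mu(Z)=1$. The signed measure $\chi(g)$ of the interval from $x$ to $gx$ is the required homomorphism. This proves the claim.

Assume that (a) fails. On the line, and hence on $I$, we show by induction that (b) holds as soon as $H^{(n-1)}$ moves $x$. We may suppose that $H$ is finitely generated. Pick $t_1$ with $\chi(t_1)\ne0$, and obtain $t_2,\ldots,t_n$ by applying the inductive hypothesis to $H'$. The point $t_1^{p_1}\cdots t_n^{p_n}x$ determines the value $p_1\chi(t_1)$ of $\chi$. So it determines $p_1$, and then all of $p$.

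On the circle, again take $H$ finitely generated. Let $\tilde H$ be the group of all lifts to $\R$ of its elements, and let $\tilde x$ be a lift of $x$. For any finite subset of $\tilde H$, the ball of radius $r$ in the orbit of $\tilde x$ projects to $S^1$ with multiplicity $O(r)$. So (a) fails for $\tilde H$ too. The homomorphism $\chi$ of $\tilde H$ is monotone and nonzero, and hence is nonzero on the unit translation. Apply the previous paragraph to $\tilde H'$. The resulting points are distinct modulo $\Z$, since $\chi$ vanishes on $\tilde H'$.
\end{proof}

\section{Common supports in $C^1$ actions of free products}

In this section we prove Theorem~\ref{t:overlap}. We play two lemmas against each other, of which the first is purely topological.

\begin{lem}\label{l:nocompact}
Let $H\le\Homeo_+(M)$ be a free product of two nontrivial groups, with $\Fix H\ne\varnothing$. Then no nontrivial element of $H$ is the identity on a neighborhood of $\Fix H$.
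\end{lem}
\begin{proof}
The elements that are the identity near $\Fix H$ form a normal subgroup. If it is nontrivial, then by Section~\ref{ss:free} it contains a nontrivial free group $N$ that is normal in $H$.

The support of each $g\in N$ meets finitely many components of $M\setminus\Fix H$, each in a relatively compact subset. Choose $g\in N\setminus\{1\}$ whose support meets the fewest components, and let $U$ be one of them. As $H$ has no fixed point in $U$, some $u\in H$ moves $U\cap\supp g$ off itself. The commutator $[g,ugu^{-1}]\in N$ is trivial on $U$, and on every component where $g$ is trivial. By minimality it is the identity.

Since $N$ is free, $g$ and $ugu^{-1}$ have a common nontrivial power. They therefore have the same support, contrary to the choice of $u$.
\end{proof}

\begin{lem}\label{l:germ}
Let $A_1,A_2\subseteq\Diff^1_+(M)\setminus\{1\}$ be nonempty finite sets that generate a free product $H=\form{A_1}*\form{A_2}$, with $\Fix H\ne\varnothing$. Suppose that each point in some neighborhood of $\Fix H$ is fixed by an element of $A_1$ and by an element of $A_2$. Then some nontrivial element of $H$ is the identity on a neighborhood of $\Fix H$.
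\end{lem}
\begin{proof}
Fix a nonprincipal ultrafilter on $\mathbb N$. Let $X$ be the set of sequences in $M$ that converge to a point of $\Fix H$, where we identify sequences that agree almost everywhere. The group $H$ acts on $X$. It suffices to find a nontrivial element that acts trivially on $X$.

\begin{claim}
If $T\subseteq H$ is finite and $\xi\in X$ is not fixed by $\form T$, then some $a\in T$ moves every point of the orbit $\form T\xi$.
\end{claim}

Let $\xi=(x_j)$ converge to $p$. No point of the orbit is the constant sequence $p$. If $a'(p)\ne1$ for some $a\in T$, then $p$ is an isolated fixed point of $a$, and we are done.

Otherwise, choose $a\in T$ that maximizes $\delta_j=|ax_j-x_j|$ for almost all $j$. Then $\delta_j>0$ almost everywhere. Along the ultrafilter, each $g\in\form T$ satisfies $|gx_j-x_j|=O(\delta_j)$. As $a'(p)=1$, the Mean Value Theorem gives
\[a(gx_j)-gx_j=ax_j-x_j+o(\delta_j)\ne0.\]
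This proves the claim.

For nonempty subsets $E_i\subseteq A_i$, put $E=E_1\cup E_2$. Call an orbit of $\form E$ in $X$ \emph{admissible} if each of its points is fixed by an element of $E_1$ and by an element of $E_2$. We show by induction on $\#E$ that some nontrivial $w\in\form E$ acts trivially on all admissible orbits.

If $E_1$ or $E_2$ is a singleton, its element will do. Otherwise, for each $a\in E$ let $w_a$ be the element obtained for $E\setminus\{a\}$. Choose $w\ne1$ in the intersection of the normal closures of the $w_a$ in $\form E=\form{E_1}*\form{E_2}$.

Let $O$ be an admissible orbit with more than one point. By the claim, some $a\in E$ moves all points of $O$. So $O$ is a union of orbits that are admissible for $E\setminus\{a\}$. Hence $w_a$ acts trivially on $O$, and so do its normal closure and $w$. This completes the induction.

By hypothesis, all orbits are admissible for $E=A_1\cup A_2$, and the lemma follows.
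\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:overlap}]
Suppose that the intersection is empty. Let $t$ generate the free factor $\Z$, and put $S_1=S$ and $S_2=tSt^{-1}$. Every point of $M$ is fixed by an element of $S_1$ and by an element of $S_2$.

Choose a maximal subset $A\subseteq S_1\cup S_2$ that has a common fixed point. Put $A_i=A\cap S_i$ and $H=\form A$. By maximality, the other elements of $S_1\cup S_2$ have no fixed point in the compact set $\Fix H$, and hence none near it. So every point near $\Fix H$ is fixed by an element of $A_1$ and by an element of $A_2$. In particular, both sets are nonempty, and $H=\form{A_1}*\form{A_2}$. Now Lemma~\ref{l:germ} contradicts Lemma~\ref{l:nocompact}.
\end{proof}

\section{Proofs of the two obstructions}\label{s:obs}

Throughout this section, either $\omega$ is narrow or $\omega(x)=x^\tau$ with $0<\tau<1$. We fix an integer $n$ as follows.

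In the H\"older case, let $n=\lceil\tau^{-2}\rceil$. In the narrow case, there are positive integers $N,A$ and an unbounded set $\Sigma\subseteq(1,\infty)$ such that $L^N(s)\le A\log s$ for $s\in\Sigma$, and we let $n=N+2A$. In this case, the inequality $\sigma-L^N(\sigma)=\sum_{j<N}\Lambda(L^j(\sigma))\le N\Lambda(\sigma)$ gives
\begin{equation}\label{e:Lambda}
\Lambda(\sigma)\ge(\sigma-A\log s)/N\qquad\text{for }s\in\Sigma\text{ and }0\le\sigma\le s.
\end{equation}

Let $H$ be a group of homeomorphisms of $M$. We say that a point $x$ \emph{marks} an open set $\Omega$ for $H$ if $g\Omega\cap h\Omega=\varnothing$ whenever $g,h\in H$ and $gx\ne hx$.

\subsection{Contracting with little distortion}

\begin{lem}\label{l:cheap}
Let $\omega$ be narrow. Suppose that $x$ marks $\Omega$ for $H\le\Dw(M)$, and that $H^{(n)}$ does not fix $x$. Then for all large $s\in\Sigma$ there is $g_s\in H$ such that $|g_s\Omega|\le e^{-s}$ and $\kappa(g_s;J)=o(s)$, uniformly over intervals $J\subseteq\Omega$.
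\end{lem}
\begin{proof}
We apply Lemma~\ref{l:growth}. In case (a), we have $\#B_r\ge e^s$ for some $r=O(s)$. The images of $\Omega$ under the geodesic words are pairwise disjoint, so $|w_p\Omega|\le e^{-s}$ for some $p\in B_r$. By~\eqref{e:path}, we have $\kappa(w_p;J)\le Cr\,\omega(1/r)=o(s)$.

In case (b), the sets $\Omega_p=t_1^{p_1}\cdots t_n^{p_n}\Omega$ are pairwise disjoint. Put
\[m(p_i,\ldots,p_n)=\sum_{p_1,\ldots,p_{i-1}\in\Z}|\Omega_p|,\]
so that the total sum $m(\varnothing)$ is at most $1$. Define a nonincreasing sequence by
\[s_1=s,\qquad s_{i+1}=\max\{0,\,L(s_i)-\tfrac12\log s\}.\]
Then $s_{N+1}\le L^N(s)\le A\log s$. Each further step subtracts at least $\frac12\log s$ until $0$ is reached, so $s_{n+1}=0$.

We choose $p_n,\ldots,p_1$ in this order. Suppose that $m(p_{i+1},\ldots,p_n)\le e^{-s_{i+1}}$, and let $R_i=\lceil e^{s_i-s_{i+1}}\rceil$. There is $p_i\in[0,R_i)$ with
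\[m(p_i,\ldots,p_n)\le e^{-s_{i+1}}/R_i\le e^{-s_i}.\]
By~\eqref{e:path}, the distortion of $t_i^{p_i}$ on $t_{i+1}^{p_{i+1}}\cdots t_n^{p_n}J$ is at most
\[CR_i\,\omega(e^{-s_{i+1}}/R_i)\le2Ce^{s_i-s_{i+1}}\omega(e^{-s_i})=2Ce^{L(s_i)-s_{i+1}}\le2C\sqrt s.\]
So $g_s=t_1^{p_1}\cdots t_n^{p_n}$ has the required properties.
\end{proof}

\subsection{Detours through a centralizer}

Suppose that $y$ commutes with $z$ and moves a component $J$ of $\supp z$. By Lemma~\ref{l:kopell}, the powers of $y$ must distort $J$ more and more. On the other hand, \eqref{e:detour} lets us compute this distortion after carrying $J$ elsewhere by the centralizer of $y$. If that centralizer has large orbits, then the detour makes the distortion too small.

\begin{prop}\label{p:key}
Let $y,z\in\Dw(M)$ commute, and suppose that $z$ has a fixed point. Let $J$ be a component of $\supp z$ such that the intervals $y^kJ$, for $k\in\Z$, are pairwise disjoint. If $H\le\Dw(M)$ centralizes $y$, and if $x$ marks $\Omega=\bigcup_ky^kJ$ for $H$, then $H^{(n)}$ fixes $x$.
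\end{prop}

We emphasize that $H$ is not assumed to commute with $z$.

\begin{proof}
Assume that $H^{(n)}$ moves $x$.

\emph{The H\"older case.} By Lemma~\ref{l:growth}, choose $T\subseteq H$ with $\#B_r\ge cr^n$, and let $w_p$ be the geodesic words. The intervals $w_py^kJ$ are pairwise disjoint as $p$ and $k$ vary. So the numbers $m_k=\sum_p|w_py^kJ|$ satisfy $\sum_km_k\le1$.

For each $r\ge1$ there is $p\in B_r$ with $|w_p\Omega|\le1/(cr^n)$. Let $k<l$. We apply~\eqref{e:detour} to $f=y^{l-k}$ and $g=w_p$ on the interval $y^kJ$, and bound each term by~\eqref{e:path}. This gives
\[\kappa(y^{l-k};y^kJ)\le Cr^{1-\tau}(m_k^\tau+m_l^\tau)+C(l-k)^{1-\tau}r^{-n\tau},\]
where $C$ is independent of $k$, $l$ and $r$.

For each $i\ge0$, choose $k_i\in[2^i,2^{i+1})$ with $m_{k_i}\le2^{-i}$. Taking $r=\lceil2^{i\tau}\rceil$, we get
\[\kappa(y^{k_{i+1}-k_i};y^{k_i}J)\le C2^{-i\tau^2}+C2^{i(1-\tau-n\tau^2)}.\]
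The right side is summable, since $n\tau^2\ge1$. Hence $\kappa(y^{k_i};J)$ is bounded. But $y^{k_i}$ commutes with $z$ and $|y^{k_i}J|\to0$, which contradicts Lemma~\ref{l:kopell}.

\emph{The narrow case.} Let $s\in\Sigma$ be large, and let $g_s$ be given by Lemma~\ref{l:cheap}. Put $R=\lfloor1/\omega(e^{-s})\rfloor$, so that $R\ge e^{s/(2N)}$ by~\eqref{e:Lambda}. Choose $k\in[1,R]$ with $|y^kJ|\le1/R$. All the intervals $y^jg_sJ$ lie in $g_s\Omega$, so~\eqref{e:detour} gives
\[\kappa(y^k;J)\le o(s)+CR\,\omega(e^{-s})=o(s).\]
However, Lemma~\ref{l:kopell} and~\eqref{e:Lambda} give
\[2\kappa(y^k;J)\ge\Lambda(s/(2N))-C\ge s/(2N^2)-O(\log s).\]
This is a contradiction.
\end{proof}

\begin{prop}\label{p:cent}
Let $H\le\Dw(M)$ centralize $y\in\Dw(M)$.
\begin{enumerate}
\item If $H$ preserves an open interval $U$ whose images $y^kU$ are pairwise disjoint, then $H^{(n+1)}$ acts trivially on $U$.
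\item If $y$ has a fixed point and $H$ preserves a component $K$ of $\supp y$, then $H^{(n+2)}$ acts trivially on $K$.
\item If $y$ has no periodic point, then $H^{(n+2)}$ is trivial.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Let $z\in H$, and let $J\subseteq U$ be a component of $\supp z$. We first show that for each $g\in H$, the intervals $J$ and $gJ$ are equal or disjoint.

Suppose not. After possibly inverting $g$, we may assume that $g$ sends an endpoint $a$ of $J$ into $J$. By symmetry, let $a$ be the left endpoint. Pick $b\in J\cap gJ$, and pick $m\in\Z$ with $z^mb<\min\{ga,g^{-1}b\}$. Then $z^m$ and $gz^m$ send $V=(a,b)$ to disjoint subintervals of $V$. They do the same to every $y^kV$. But both maps preserve the intervals $y^kU$, whose lengths tend to $0$. So their derivatives on $y^kU$ tend uniformly to $1$, which is a contradiction.

It follows that $\inf J$ marks $\bigcup_ky^kJ$ for $H$. By Proposition~\ref{p:key}, the group $H^{(n)}$ preserves every such interval $J$.

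Consequently, if two elements of $H^{(n)}$ have components of support in $U$ that meet, then these components coincide. So on each such component, every element of $H^{(n)}$ is either trivial or fixed point free. By H\"older's Theorem, $H^{(n)}$ acts on it as an abelian group. This proves (1).

(2) Identify $K$ with $(0,b)$, and assume that $yx>x$ on $K$. We claim that every $h\in H'$ has a fixed point in $K$.

Suppose that $h$ has none. Since $K/\form y$ is compact, we may replace $h$ by a power and assume that $h\ge y$ on $K$. For the same reason, each $g\in H$ satisfies $y^{-j}\le g\le y^j$ on $K$ for some $j$. As $h$ is a product of commutators, $h'(0)=1$. Hence $y'(0)=1$, and then $g'(0)=1$ for all $g\in H$.

Write $\Delta_g(x)=gx-x$. As $x\to0$, the Mean Value Theorem gives $\Delta_{fg}=\Delta_f+\Delta_g+o(|\Delta_g|)$. In particular $\Delta_{y^j}=O(\Delta_y)$, so that $\Delta_g=O(\Delta_y)$ for all $g\in H$. Thus $g\mapsto\Delta_g$ is additive up to $o(\Delta_y)$, and so $\Delta_h=o(\Delta_y)$. This contradicts $h\ge y$, and the claim follows.

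Since $\Fix h$ is $y$--invariant, we get $y^{-1}x<hx<yx$ for all $h\in H'$ and $x\in K$. So each component $U$ of $K\setminus\Fix H'$ has both endpoints in $K$. The map $y$ permutes these components, and no nontrivial power of $y$ preserves one. We now apply (1) to $H'$ and $U$.

(3) Here $M=S^1$. By Poincar\'e's Theorem, there is a monotone map $\pi$ semi-conjugating $y$ to an irrational rotation, and $\pi$ is unique up to a rotation. Hence $H$ descends under $\pi$ to a group of rotations, and $H'$ preserves every fiber of $\pi$. We apply (1) to $H'$ and the interior of each nondegenerate fiber.
\end{proof}

\subsection{Completing the proofs}

\begin{proof}[Proof of Theorem~\ref{t:main} (1)]
Suppose that $(G\times\form z)*\Z\le\Dw(M)$. Since $G$ is not solvable, Proposition~\ref{p:cent} (3) lets us replace $z$ by a power that has a fixed point. Pick $c\in G^{(2n+2)}\setminus\{1\}$. By Theorem~\ref{t:overlap}, some component $K$ of $\supp z$ meets $\supp c$.

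By Proposition~\ref{p:cent} (2), the group $G^{(n)}$ cannot preserve $K$. So it moves the left endpoint of $K$, and this point marks $K$ for $G$. Lemma~\ref{l:cheap} provides $g_s\in G$ with $|g_sK|\le e^{-s}$ and $\kappa(g_s;K)=o(s)$. But Lemma~\ref{l:kopell} and~\eqref{e:Lambda} give $2\kappa(g_s;K)\ge s/N-O(\log s)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:holder}]
Suppose that $G*\Z\le\Diff_+^{1+\tau}(M)$, where we may take $\tau<1$. Each of $y_1,y_2,z$ has a non-solvable centralizer. By Proposition~\ref{p:cent} (3), we may pass to powers and assume that each has a fixed point. Let $H_i$ be the centralizer of $y_i$ in $G$, and choose nontrivial elements
\[c_0\in\form{y_1,y_2}^{(n+2)},\qquad c_1\in H_1^{(2n+2)},\qquad c_2\in H_2^{(2n+2)}.\]
By Theorem~\ref{t:overlap}, some point $x$ is moved by all of $z,c_0,c_1,c_2$. Let $J$ be the component of $\supp z$ that contains $x$.

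If $y_1$ and $y_2$ both preserved $J$, then $c_0$ would fix $x$ by Proposition~\ref{p:cent} (2). So we may assume that $y_1J\cap J=\varnothing$. Then $J$ lies in a component $K$ of $\supp y_1$, and the intervals $y_1^kJ\subseteq K$ are pairwise disjoint.

The left endpoint of $K$ marks $\bigcup_ky_1^kJ$ for $H_1$. By Proposition~\ref{p:key}, the group $H_1^{(n)}$ preserves $K$. By Proposition~\ref{p:cent} (2), the group $H_1^{(2n+2)}$ acts trivially on $K$. This is impossible, since $c_1$ moves $x$.
\end{proof}

\section{Faithful actions for wide moduli}\label{s:constr}

In this section $\omega$ is wide, and we prove Theorem~\ref{t:main} (2). Let $\DD$ be the group of those $f\in\Dw(I)$ with $f'(0)=f'(1)=1$. Its elements extend by the identity, so it suffices to find an embedding into $\DD$.

We write $\|f\|$ for the least constant $c$ such that $|f'(x)-f'(y)|\le c\,\omega(|x-y|)$ on the domain of $f$. The following facts are immediate from the chain rule and the concavity of $\omega$.

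\begin{enumerate}[(N1)]
\item The norm of a fixed word in $f_1,\ldots,f_k\in\DD$ tends to $0$ with $\max_i\|f_i\|$.
\item Conjugate $f\in\DD$ affinely onto an interval of length $\ell\le1$. The result has norm at most $\|f\|/\ell$. If $f$ is $C^2$, it also has norm at most $\sup|f''|/\omega(\ell)$.
\item Consider countably many closed intervals in $I$ with disjoint interiors. On each, take a diffeomorphism of norm at most $\epsilon$ whose derivative is $1$ at both endpoints. Extended by the identity, these define an element of $\DD$ of norm at most $2\epsilon$.
\end{enumerate}

\subsection{Iterated wreath products}

Let $e_i$ be the permutation of $\Z^N$ that adds $1$ to $p_i$ if $p_1=\cdots=p_{i-1}=0$, and fixes $p$ otherwise. Put $W_N=\form{e_1,\ldots,e_N}$. The next lemma is the classical Magnus rewriting argument.

\begin{lem}\label{l:magnus}
Let $F$ be a free group and let $S\subseteq F\setminus\{1\}$ be finite. For some $N\ge1$ there is a homomorphism $\theta\colon F\to W_N$ such that $\theta(g)$ moves $0$ for all $g\in S$.
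\end{lem}
\begin{proof}
We use induction on the total length of $S$, the case $S=\varnothing$ being trivial. Let $a$ be a free generator that occurs in $S$. The subgroup $F_0$ of words with exponent sum zero in $a$ is free on the elements $b_m=a^{-m}ba^m$, where $m\in\Z$ and $b\ne a$ is a free generator. In this basis, $S\cap F_0$ has smaller total length.

By induction, there is a suitable $\theta_0\colon F_0\to W_{N-1}$ for $S\cap F_0$. We may take it to be trivial on the $b_m$ that do not occur in $S\cap F_0$. Identify $W_{N-1}$ with $\form{e_2,\ldots,e_N}$, which is supported on $\{0\}\times\Z^{N-1}$, and set
\[\theta(a)=e_1,\qquad\theta(b)=\prod_me_1^m\theta_0(b_m)e_1^{-m}.\]
Then $\theta(F_0)$ acts on $\{0\}\times\Z^{N-1}$ through $\theta_0$, while each element outside $F_0$ changes the first coordinate.
\end{proof}

\begin{lem}\label{l:shift}
For each $\epsilon>0$ there are $a\in\DD$ with $\|a\|<\epsilon$ and pairwise disjoint closed intervals $Q(m)\subseteq(0,1)$, for $m\in\Z$, such that $a$ maps $Q(m)$ affinely onto $Q(m+1)$. Moreover, for some $c>0$ and $R\ge3$,
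\[|Q(m)|=\frac c{(R+|m|)\log^2(R+|m|)}.\]
\end{lem}
\begin{proof}
Write $k=R+|m|$, and let $\lambda_m$ be proportional to $1/(k\log^2k)$, with $\sum_m\lambda_m=1$. For large $R$ we have $\lambda_m\ge1/(k\log^2k)$. Tile $(0,1)$ by intervals $[x_m,x_{m+1}]$ of length $\lambda_m$, and let $Q(m)$ be their middle thirds.

Fix a smooth nondecreasing function $P$ on $[0,1]$ that equals $0$ near $0$, equals $1$ near $1$, and is the identity on $[1/3,2/3]$. Define
\[a(x_m+\lambda_mv)=x_{m+1}+\lambda_mv+(\lambda_{m+1}-\lambda_m)P(v)\qquad(0\le v\le1).\]
This maps $Q(m)$ affinely onto $Q(m+1)$, and $a'=1$ near each $x_m$.

Since $\lambda_{m+1}/\lambda_m=1+O(1/k)$, we have $a'=1+O(1/k)$ on $[x_m,x_{m+1}]$, and the norm of $a$ there is $O\bigl(1/(k\,\omega(\lambda_m))\bigr)$. With $s=\log(k\log^2k)$, we have
\[k\,\omega(\lambda_m)\ge k\,\omega(e^{-s})\ge e^{L(s)}/s^2.\]
As $\omega$ is wide, this tends to infinity with $R$, uniformly in $m$. The estimates on the pieces combine as in (N3).
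\end{proof}

\subsection{Inserting a commuting flow}

\begin{prop}\label{p:block}
Let $N\ge1$ and $\epsilon>0$. There are elements $t_1,\ldots,t_N\in\DD$, a flow $(z^r)_{r\in\R}$ in $\DD$, and pairwise disjoint closed intervals $I_p$, for $p\in\Z^N$, with the following properties.
\begin{enumerate}
\item Each $t_i$ commutes with the flow, and maps $I_p$ onto $I_{e_ip}$ by a $C^\infty$ diffeomorphism.
\item The flow preserves each $I_p$, is $C^\infty$ on it, and acts freely on its interior.
\item We have $\|t_i\|<\epsilon$ for all $i$, and $\|z^r\|<\epsilon$ for $|r|\le1$.
\end{enumerate}
\end{prop}
\begin{proof}
Fix a small $\delta\in(0,1)$.

\emph{Step 1: the intervals.} Let $Q_0=I$. Given $Q_{i-1}$, conjugate a map from Lemma~\ref{l:shift} affinely onto $Q_{i-1}$, and extend it by the identity to $a_i\in\DD$. By (N2) and (N3), we can arrange that $\|a_i\|<\delta$. Let $Q_i\subseteq Q_{i-1}$ be the copy of $Q(0)$. Let $R_i$ and $\lambda_i(m)$ be the values of $R$ and $|Q(m)|$ used at this stage.

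The intervals $I_p=a_1^{p_1}\cdots a_N^{p_N}Q_N$ are pairwise disjoint, and have lengths
\[\ell_p=\lambda_1(p_1)\cdots\lambda_N(p_N).\]
If $p_j\ne0$ for some $j<i$, then $I_p$ is disjoint from $Q_{i-1}$, so $a_i$ is the identity on $I_p$. Otherwise $I_p\subseteq a_i^{p_i}Q_i$. In both cases $a_i$ maps $I_p$ affinely onto $I_{e_ip}$.

\emph{Step 2: a weight function.} For $p\ne0$, let $p^-$ be obtained by moving the first nonzero coordinate of $p$ one step toward $0$. Define
\[u(0)=0,\qquad u(p)=u(p^-)+\omega(\ell_p).\]
If $e_ip\ne p$, then $\{p,e_ip\}=\{q,q^-\}$ for some $q$, and $\ell_q\le\ell_{q^-}$. Therefore
\begin{equation}\label{e:lip}
|u(e_ip)-u(p)|\le\omega(\ell_p).
\end{equation}

\begin{claim}
For all but finitely many $p$, we have $e^{-\delta u(p)}\le\ell_p$.
\end{claim}

Otherwise, there are points $p$ with $s=\log(1/\ell_p)$ arbitrarily large and $u(p)\le s/\delta$. Let $e^{-s_i}$ be the length of the interval indexed by $(0,\ldots,0,p_i,\ldots,p_N)$. Thus $s_1=s$, and $s_{N+1}=\log(1/\ell_0)$ does not depend on $p$.

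Suppose that $p_i\ne0$. The sum defining $u(p)$ has $|p_i|$ terms in which the first nonzero coordinate is the $i$--th. Each is at least $\omega(e^{-s_i})$, so
\[s/\delta\ge|p_i|\,e^{L(s_i)-s_i}.\]
Moreover, $\lambda_i(p_i)\ge e^{-s}$ gives $\log(R_i+|p_i|)\le s+C$, and hence
\[e^{s_i-s_{i+1}}=\lambda_i(0)/\lambda_i(p_i)\le C|p_i|s^2.\]
Together these give $s_{i+1}\ge L(s_i)-4\log s$ for large $s$. This also holds when $p_i=0$, since then $s_{i+1}=s_i$. As $L$ is nondecreasing and $1$--Lipschitz, induction yields
\[s_{N+1}\ge L^N(s)-4N\log s.\]
The right side tends to infinity because $\omega$ is wide. This contradiction proves the claim.

\emph{Step 3: the flow.} We use a standard flattening of the affine group (cf.~\cite{Tsu84}). Choose a smooth diffeomorphism $\xi\colon(0,1)\to\R$ equal to $-e^{1/x}$ near $0$ and to $e^{1/(1-x)}$ near $1$. In this coordinate, let $\phi^r$ be the map $\xi\mapsto\xi+r$, and let $\psi^b$ be the map $\xi\mapsto e^{-b}\xi$.

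Near $0$, these flows are generated by $x^2e^{-1/x}\partial_x$ and $x^2\partial_x$, and similarly near $1$. So they are smooth flows in $\DD$. For parameters in $[-1,1]$, their second derivatives are $O(|r|)$ and $O(|b|)$ respectively. They satisfy
\[\psi^b\phi^r\psi^{-b}=\phi^{re^{-b}}.\]

Let $\alpha_p\colon I\to I_p$ be the increasing affine bijection, and let $\eta>0$. On $I_p$ define
\[z^r=\alpha_p\,\phi^{r\eta e^{-\delta u(p)}}\alpha_p^{-1},\qquad\sigma_i=\alpha_p\,\psi^{\delta(u(e_ip)-u(p))}\alpha_p^{-1}.\]
Extend these maps by the identity, and put $t_i=a_i\sigma_i$. On $I_p$ we have
\[t_i=\alpha_{e_ip}\,\psi^{\delta(u(e_ip)-u(p))}\alpha_p^{-1}.\]
So the relation between $\phi$ and $\psi$ shows that $t_iz^r=z^rt_i$ on $I_p$. Off the invariant set $\bigcup_pI_p$, the flow is trivial. This gives (1) and (2).

By (N2), (N3) and~\eqref{e:lip}, we have $\sigma_i\in\DD$ and $\|\sigma_i\|\le C\delta$, with $C$ independent of $\delta$. By (N1), we get $\|t_i\|<\epsilon$ if $\delta$ was chosen small enough.

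Finally, the claim and the inequality $\ell_p\le\omega(\ell_p)$ show that $e^{-\delta u(p)}/\omega(\ell_p)$ is bounded. By (N2) and (N3), the flow lies in $\DD$, and $\|z^r\|<\epsilon$ for $|r|\le1$ once $\eta$ is small.
\end{proof}

\subsection{The free product}

\begin{proof}[Proof of Theorem~\ref{t:main} (2)]
Put $H=G\times\Z^d$ and $P=H*\form t$. Fix a finite generating set of $P$, consisting of $t$ and generators of $G$ and $\Z^d$.

\begin{claim}
For each $w\in P\setminus\{1\}$ and $\epsilon>0$, there is a homomorphism $\rho\colon P\to\DD$ such that $\rho(w)\ne1$ and the images of the generators have norm less than $\epsilon$.
\end{claim}

Write
\[w=h_0\,(h_1^{-1}t^{m_1}h_1)\cdots(h_k^{-1}t^{m_k}h_k),\]
where $h_j\in H$ and $m_j\ne0$, and where $h_j\ne h_{j+1}$ for $1\le j<k$. Let $E=\{1,h_0,\ldots,h_k\}$.

Map $G$ to a finitely generated free group $F$, injectively on the projection of $E$ to $G$. By Lemma~\ref{l:magnus}, there is $\theta\colon F\to W_N$ under which distinct elements of this projection send $0$ to distinct points. Write the $\theta$--images of the free generators as words in the $e_i$, and replace each $e_i$ by the map $t_i$ of Proposition~\ref{p:block}. Embed $\Z^d$ into the flow, with generators of time at most $1$. This defines $\rho$ on $H$. By (N1), we may assume that the generators have norm less than $\epsilon$.

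Let $x$ be an interior point of $I_0$. The points $\rho(h)x$, for $h\in E$, are pairwise distinct: any two lie in different intervals $I_p$, or else differ by a nonzero time of the flow. If $h_0\ne1$, we finish by setting $\rho(t)=1$.

Suppose that $h_0=1$. Choose an open interval $U$ with $x\in U\subseteq I_0$ such that the sets $\rho(h)U$, for $h\in E$, have pairwise disjoint closures. We regard $w$ as a nontrivial reduced word in the letters $h^{-1}th$, for $h\in E$.

The corresponding word map on $\mathrm{PSL}_2(\R)$ is analytic, and it is nonconstant since $\mathrm{PSL}_2(\R)$ contains free groups of all finite ranks. So it is nontrivial on tuples arbitrarily close to the identity. Cut these M\"obius maps off outside a fixed neighborhood of $x$. We obtain smooth diffeomorphisms $f_h$, compactly supported in $U$ and arbitrarily $C^2$--close to the identity, on which the word is nontrivial.

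Define $\rho(t)=\rho(h)f_h\rho(h)^{-1}$ on $\rho(h)U$ for each $h\in E$, and let $\rho(t)$ be the identity elsewhere. Then $\rho(h^{-1}th)=f_h$ on $U$, so that $\rho(w)\ne1$. Each $\rho(h)$ is smooth on $I_0$, so we can make $\|\rho(t)\|<\epsilon$. This proves the claim.

Now enumerate $P\setminus\{1\}=\{w_1,w_2,\ldots\}$, and tile $[0,1)$ by intervals of lengths $2^{-j}$, for $j\ge1$. On the $j$--th interval, place an affine copy of the action given by the claim for $w_j$ and $\epsilon=2^{-j}$. By (N2) and (N3), each generator of $P$ acts as an element of $\DD$. No $w_j$ acts trivially, so $P$ embeds into $\DD$.
\end{proof}

\section{Right-angled Artin groups and mapping class groups}

We use three known facts.
\begin{enumerate}[(i)]
\item If $\Gamma\notin\KK_3$, then $A(\Gamma)$ contains $(F_2\times\Z)*\Z$; see~\cite[Lemma 5.1]{KK18}.
\item The group $A(P_4)$ contains $A(\Gamma)$ for every finite forest $\Gamma$; see~\cite{KK13}.
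\item A finite graph with at least two vertices and no full subgraph $P_4$ is either disconnected or a nontrivial join; see~\cite{CLB}.
\end{enumerate}

\begin{lem}\label{l:minimal}
If $\Gamma\notin\CS$, then $A(\Gamma)$ contains $G*\Z$, where $G$ is one of
\[A(P_4),\qquad F_2\times F_2,\qquad\bigl((F_2\times\Z)*\Z\bigr)\times\Z.\]
\end{lem}
\begin{proof}
If $P_4$ is a full subgraph of $\Gamma$, then $A(\Gamma)$ contains $A(P_4)*\Z$ by (ii). Otherwise, (iii) shows that every full subgraph of $\Gamma$ is a join of single vertices and disconnected graphs. As $\Gamma\notin\CS$, one of the join factors of $\Gamma$ is disconnected and has a component $\Theta$ that is not basic. In particular, $A(\Theta)*\Z\le A(\Gamma)$.

The graph $\Theta$ is connected and not complete. So it has at least two join factors, and at least one of them is disconnected. If two are disconnected, then $F_2\times F_2\le A(\Theta)$.

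In the remaining case, $\Theta$ is the join of a nonempty complete graph with a disconnected graph $\Theta_1\notin\KK_2$. Some component of $\Theta_1$ is not complete, and so contains $P_3$ as a full subgraph. Hence $A(\Theta_1)$ contains $(F_2\times\Z)*\Z$, and $A(\Theta)$ contains the third group on the list.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:raag}]
Part (1) is~\cite[Proposition 5.2]{KK18}.

(2) If $\omega$ is narrow, there is no embedding, by (i) and Theorem~\ref{t:main} (1). Let $\omega$ be wide. The group $\DD$ contains $\DD\times\DD$, acting on disjoint subintervals. So it suffices to embed into $\DD$ a finite free product of groups $\Z^{d_i}\times G_i$, where each $G_i$ is a free product of free abelian groups.

Let $G$ be the free product of the $G_i$, and let $d=\max d_i$. The group in question embeds into a free product of copies of $G\times\Z^d$, and hence into $(G\times\Z^d)*\Z$. The group $G$ is fully residually free: given finitely many normal forms, map each free abelian factor to $\Z$ without killing any of their syllables. So the construction of Section~\ref{s:constr} applies.

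(3) Graphs in $\CS$ have no full subgraph $P_4$, since $P_4$ is connected, is not a join, and is not complete. By Lemma~\ref{l:minimal}, it remains to check that the three groups listed there satisfy the hypothesis of Theorem~\ref{t:holder}.

For $A(P_4)$, with consecutive vertices $a,b,c,d$, take $z=b$, $y_1=c$ and $y_2=aca^{-1}$. The centralizers of $y_1$ and $y_2$ contain conjugates of $\form{b,d}\cong F_2$.

For $F_2\times F_2$, let $y_1,y_2$ generate the first factor, and take $z\ne1$ in the second.

For $((F_2\times\form y)*\form t)\times\form z$, take $y_1=y$ and $y_2=tyt^{-1}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:mcg}]
Each of these mapping class groups and braid groups contains $A(P_4)$; see~\cite{Kob,BKK19}. Nontrivial powers of the standard generators of $A(P_4)$ generate another copy of $A(P_4)$. So every finite index subgroup contains such a copy, and Theorem~\ref{t:raag} (3) applies.
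\end{proof}

\end{document}
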